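\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Hypermetric and locally $\ell_1$ spaces of nearly maximal $\ell_1$-distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every $n$-point metric space of negative type embeds in $\ell_1$ with distortion
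$O(\sqrt{\log n})$. We show that the classical strengthenings of negative type do not improve
the exponent $1/2$, even when they are imposed together. For all $n$ and $r$ we construct a
space with at most $n$ points that satisfies every hypermetric inequality, whose $r$-point
subspaces all embed isometrically in $\ell_1$, and whose $\ell_1$-distortion is at least
$c\sqrt{\log n}/(\log r+\log\log n)^3$. In particular, the largest $\ell_1$-distortion of an
$n$-point hypermetric space is $(\log n)^{1/2-o(1)}$.

It follows that the Goemans--Linial relaxation of uniform Sparsest Cut keeps an integrality gap
of $(\log n)^{1/2-o(1)}$ after one adds all hypermetric inequalities and $(\log n)^{o(1)}$
levels of the Sherali--Adams hierarchy.
\end{abstract}

\section{Introduction and Synopsis}

The metric of a finite weighted tree is a positive combination of cuts, one for each edge.
General positive combinations of cuts are exactly the finite subspaces of $\ell_1$. These are
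hard to recognize, and a long tradition describes them approximately by inequalities. The two
classical families are the negative type inequalities of Schoenberg \cite{S} and the
hypermetric inequalities of Deza and Kelly \cite{DL,K}. They fit into the chain
\[
\text{tree metric}\ \Longrightarrow\ \ell_1\text{-embeddable}\ \Longrightarrow\
\text{hypermetric}\ \Longrightarrow\ \text{negative type}.
\]
The middle implication is reversible on six points but not on seven \cite{DL}. This paper
determines, up to a power of $\log\log n$, how badly its converse can fail on $n$ points.

Write $c_1(X,d)$ for the least distortion of an embedding of $(X,d)$ in $\ell_1$. For negative
type alone the picture is complete. Goemans and Linial asked whether $c_1$ is bounded on this
class, and Khot and Vishnoi \cite{KV} showed that it is not. The largest value on $n$ points has
order $\sqrt{\log n}$. The lower bound is due to Naor and Young \cite{NY}, who use the
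Heisenberg group, and the upper bound to Chang, Naor and Ren \cite{CNR}.

Much less is known once further inequalities are imposed. Khot and Saket \cite{KS} and
Raghavendra and Steurer \cite{RS} obtained unbounded distortion for spaces of negative type
whose small subspaces embed isometrically in $\ell_1$. The short code of Barak \textit{et al}.\
\cite{BGH}, see also Kane and Meka \cite{KM}, improved the parameters of such constructions, but
the resulting lower bounds are of the form $(\log n)^{o(1)}$. Charikar, Makarychev and
Makarychev \cite{CMM} have much larger bounds for locally $\ell_1$ spaces, without negative
type. We know of no earlier lower bound that is a positive power of $\log n$ for hypermetric
spaces, or for spaces of negative type whose five-point subspaces embed isometrically in
$\ell_1$. Our main result gives the optimal power under all of these conditions at once. The
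terms are defined in Section 2.

\begin{thm}\label{MAIN}
There is an absolute constant $c>0$ such that, for all integers $n,r\ge4$, some metric space
$(X,d)$ with at most $n$ points has the following properties.
\begin{enumerate}
\item[(a)] $(X,d)$ is hypermetric, and so has negative type.
\item[(b)] Every subspace with at most $r$ points embeds isometrically in $\ell_1$.
\item[(c)] $(X,d)$ is $\lfloor\log_2r\rfloor$-consistent.
\item[(d)] $\displaystyle c_1(X,d)\ge\frac{c\sqrt{\log n}}{(\log r+\log\log n)^3}$.
\end{enumerate}
\end{thm}

The bound in (d) is $(\log n)^{1/2-o(1)}$ for every $r\le\exp((\log n)^{o(1)})$. Note that (a)
places no restriction on the number of points or on the size of the coefficients.

Our starting point is the paper of Doust and Weston \cite{DW}. They computed the slack, or
\textit{gap}, in the negative type inequalities of a finite tree, and used it to absorb a
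perturbation of the metric. We apply this principle at many scales simultaneously. Our metric is
$d=d_0+\Lambda d_1$. The term $d_0$ is a squared Hilbert distance that is close to the distance
defined by a \textit{signed} measure on cuts. The term $d_1$ is an average of ultrametrics,
which are tree metrics, and it supplies the slack. For a hypermetric inequality, the slack at the
finest scale bounds the number of points that can be involved in a violation. The other scales
then pay for moving those points to a few centres.

Several ingredients come from earlier work. Repairing approximate local solutions with a small
amount of noise is an idea found in \cite{CMM,KS,RS}, and bounding transportation cost by
hierarchical partitions is a standard device \cite{C}. We also recall a 2026 preprint of OpenAI
\cite{O}, which we cite from memory and have not been able to consult. As we remember it, it
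proves a bound of the shape (d) for negative type alone, with uniform demands. It uses points
rounded in many random frames, a common Hilbertian kernel repaired by a multiscale term, and a
smoothing argument. That scheme, which underlies the point set of Section 3 and the estimate in
Section 6, should be credited to \cite{O}. The contribution claimed here is that (a), (b) and
(c) can be achieved together with (d). No result of \cite{O} is used.

Section 2 fixes the terminology. Section 3 constructs the space. Section 4 proves (b) and (c),
Section 5 proves (a), and Section 6 proves (d) and gives the applications. Throughout, $C$
denotes an absolute constant whose value may change, and $|\cdot|$ is the Euclidean norm.

\section{Preliminaries on Hypermetrics and Local Embeddability}

\begin{defn}
Let $d$ be a symmetric function on pairs from a finite set $X$ that vanishes on the diagonal.
\begin{enumerate}
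\item[(a)] $d$ has \textit{negative type} if $\sum_{p,q}b_pb_qd(p,q)\le0$ for all
$b\in\R^X$ with $\sum_pb_p=0$.
\item[(b)] $d$ is \textit{hypermetric} if the same inequality holds for all $b\in\Z^X$ with
$\sum_pb_p=1$.
\item[(c)] A signed measure $\nu$ on $\{-1,1\}^X$ \textit{represents} $d$ if
$d(p,q)=\nu[1-f_pf_q]$ for all $p,q$. Here $\nu[F]=\int F(f)\,d\nu(f)$.
\item[(d)] $d$ is \textit{$\kappa$-consistent} if it is represented by a signed measure whose
marginal on $\{-1,1\}^T$ is non negative for every $T\subseteq X$ with $|T|\le\kappa$.
\end{enumerate}
\end{defn}

We use the following standard facts, all of which are in \cite{DL}. A finite semimetric embeds
isometrically in $\ell_1$ if and only if a non negative measure represents it. Such
\textit{$\ell_1$-semimetrics} therefore form a convex cone. A function $d$ has negative type if
and only if it is a squared Hilbert distance. Finite subsets of Hilbert space embed
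isometrically in $\ell_1$.

\begin{rem}\label{CONST}
After normalization, the marginals in (d) form a compatible family of probability distributions
on the cuts of small sets. This is a solution at level $\kappa$ of the Sherali--Adams hierarchy.
It is enough to check non negativity on non constant sign patterns, because adding mass at the
two constant functions does not change $d$.
\end{rem}

The next lemma is the simplest case of a gap absorbing a perturbation.

\begin{lem}\label{EQUI}
Suppose that $|T|\le r$ and $|d(p,q)-1|\le1/(3r)$ for all distinct $p,q\in T$. Then $d$ is an
$\ell_1$-semimetric on $T$.
\end{lem}

\begin{proof}
We have $|d(p,q)^2-1|\le1/r$ off the diagonal. If $\sum b_p=0$, then
$\sum b_pb_qd(p,q)^2\le-\|b\|_2^2+\|b\|_1^2/r\le0$. So $d$ is a Hilbert distance.
\end{proof}

We also need a well known dimension-free Poincar\'e inequality \cite{P}.

\begin{lem}\label{POINC}
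If $g\in C^1([0,1]^k)$ and $x,y$ are independent and uniform in $[0,1]^k$, then
$\E|g(x)-g(y)|\le\frac12\E|\nabla g(x)|$.
\end{lem}

\begin{proof}
Let $\xi,\xi'$ be independent standard Gaussian vectors. Differentiating along
$\xi\cos\alpha+\xi'\sin\alpha$ for $0\le\alpha\le\pi/2$ gives
$\E|h(\xi)-h(\xi')|\le\sqrt{\pi/2}\,\E|\nabla h(\xi)|$. Take $h$ to be $g$ composed
coordinatewise with the Gaussian distribution function, whose derivative is at most
$1/\sqrt{2\pi}$.
\end{proof}

\section{Constructing the Metric Space}

\begin{notation}
Fix integers $r\ge4$ and $k$. We assume that $k$ exceeds a sufficiently large absolute constant
and that $\log(kr)\le k^{1/5}$. Put
\[
M=kr,\qquad L=\log M,\qquad N=M^{40},\qquad \tau=N^{-2},\qquad \tau_1=4k\tau,\qquad
\zeta=M^{-20}\tau/N .
\]
Choose integers $j_0<j_1$ such that $\ve=2^{-j_0}$ lies in $(k^{-3}/2,k^{-3}]$ and $2^{-j_1}$
lies in $(\tau/2N,\tau/N]$. Then $J=j_1-j_0+1\le CL$. Sums over $j$ run from $j_0$ to $j_1$. Let
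$\cL=(\tau/N)\Z^k\cap[-2,3]^k$, so that $\log|\cL|\le CkL$.
\end{notation}

Let $\chi(z)=(-1)^{\lfloor z\rfloor}$. Let $\theta$ be uniform on $[0,2]$ and let
$U_1,\dots,U_k$ be uniform on $[-\ve,\ve]$, all independent. Put $\bar\chi(z)=\E\chi(z+U_1)$.
The function $\bar\chi$ is $\ve^{-1}$-Lipschitz, and
\begin{equation}\label{CHI}
\E|\chi(z+\theta)-\chi(z'+\theta)|=2\dist(z-z',2\Z)\le2|z-z'|,\qquad
\E|\bar\chi(z+\theta)-\chi(z+\theta)|\le\ve .
\end{equation}
For a unit vector $u\in\{\pm k^{-1/2}\}^k$, a point $y\in\cL$ and $1\le s\le k$, write
\[
G_{y,s}=\chi(\ip uy+\theta+U_s),\qquad \bar G_y=\bar\chi(\ip uy+\theta).
\]
For $Y\subseteq\cL$, let $A_{Y,s}$ be the event that $\dist(\ip uy+\theta+U_s,\Z)\le\tau_1$ for
some $y\in Y$.

\begin{defn}
A \textit{test} is any of the following $[-1,1]$-valued functions of
$(u,\theta,U_1,\dots,U_k)$:
\begin{enumerate}
\item[(a)] $G_{y,s}$ or $\bar G_y$;
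\item[(b)] the indicator of some $A_{Y,s}$ with $|Y|\le r$, multiplied by at most $r$ factors,
each of the form $G_{y,s'}$ or $\frac12(1\pm G_{y,s'})$;
\item[(c)] $\sgn\sum_{l=1}^m\pm\chi(\ip u{y_l}+\theta)$, where $m\le3/\ve$ is odd and
$y_l\in\cL$.
\end{enumerate}
\end{defn}

There are at most $\exp(C(r+k^3)kL)\le\exp(CM^4L)$ tests.

We now choose vectors $u_{s,i}\in\{\pm k^{-1/2}\}^k$ for $1\le s\le k$ and $1\le i\le N$. Once
they are chosen, we take $(t,i)$ uniformly at random, independently of $\theta$ and the $U_s$,
and set $u=u_{t,i}$. We write $\E$ for the resulting expectation and $\E_s$ for the expectation
conditioned on $t=s$. Thus $\E=\frac1k\sum_s\E_s$.

\begin{lem}\label{DIRECTIONS}
The vectors $u_{s,i}$ can be chosen so that the following hold.
\begin{enumerate}
\item[(a)] For each $s$, no two of $u_{s,1},\dots,u_{s,N}$ are parallel, and
$\Sigma_s=\frac kN\sum_iu_{s,i}u_{s,i}^{\mathsf T}\succeq\frac12I$.
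\item[(b)] For every unit vector $v$, we have
$\frac1k\sum_s\max_i|\ip{u_{s,i}}v|\le C\sqrt{L/k}$.
\item[(c)] For every test $W$, all $y,y'\in\cL$ and all $s,s'$,
\[
\bigl|(\E-\E_s)[W(G_{y,s'}-G_{y',s'})]\bigr|\le4M^{-17}|y-y'| .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Choose the vectors independently and uniformly. We show that each property fails with
probability tending to zero as $k\to\infty$.

(a) A parallel pair occurs with probability at most $kN^22^{-k}$. The diagonal entries of
$\Sigma_s$ equal $1$. By Hoeffding's inequality, all other entries of all the $\Sigma_s$ are at
most $1/(2k)$ in absolute value, except with probability $2k^3e^{-N/8k^2}$.

(b) The sum $\sum_s\max_i|\ip{u_{s,i}}v|$ is at most the largest norm of one of the $(2N)^k$
vectors $w=\sum_s\pm u_{s,i_s}$. Each such $w$ has independent coordinates, each of which is a
normalized sum of $k$ random signs. So the mean of $e^{|w|^2/4}$ is at most $2^{k/2}$. By a union
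bound, all of these vectors satisfy $|w|^2\le8k\log(2N)$, except with probability
$2^{k/2}(2N)^{-k}$.

(c) Averaging $W(G_{y,s'}-G_{y',s'})$ over $\theta$ and the $U$'s gives a function of $u$ that is
bounded by $2|y-y'|$, by (\ref{CHI}). By Hoeffding's inequality, its average over
$u_{s,1},\dots,u_{s,N}$ is within $2M^{-17}|y-y'|$ of its mean, except with probability
$2e^{-M^6/2}$. There are at most $\exp(CM^4L)$ choices of $(W,y,y',s,s')$.
\end{proof}

Fix such vectors for the rest of the paper.

\begin{defn}
The \textit{walls of chart $s$} are the hyperplanes $\ip{u_{s,i}}x=z$ with $z\in\tau\Z$. For
$x\in(-1,2)^k$ lying on no wall, put
\[
p_s(x)=(s,a),\qquad\text{where } a_i=\tau\lfloor\ip{u_{s,i}}x/\tau\rfloor\quad(1\le i\le N).
\]
\textit{Chart $s$} is the set $X_s$ of all points $p_s(x)$, and $X=X_1\cup\dots\cup X_k$. Define
\[
\delta\bigl((s,a),(s,a')\bigr)=\frac1N\sum_i|a_i-a_i'|,
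\]
put $\delta=\infty$ between different charts, and let $\varrho=\min(\delta,\ve)$.
\end{defn}

At most $h=N(3\sqrt k/\tau+1)$ walls of a given chart meet the cube, and they divide it into at
most $(h+1)^k$ regions. Hence
\begin{equation}\label{SIZE}
\log|X|\le CkL .
\end{equation}
Distinct points of one chart satisfy $\tau/N\le\delta\le4\sqrt k$.

For $p=(s,a)$, let $\hat p$ be a point of $(\tau/N)\Z^k$ nearest to
$\Sigma_s^{-1}\frac kN\sum_ia_iu_{s,i}$. Since
$x=\Sigma_s^{-1}\frac kN\sum_i\ip{u_{s,i}}xu_{s,i}$ and $\|\Sigma_s^{-1}\|\le2$, we have, for
$p=p_s(x)=(s,a)$ and $p'\in X_s$,
\begin{equation}\label{HAT}
|\hat p-x|\le3k\tau,\qquad |a_i-\ip{u_{s,i}}{\hat p}|\le\tau_1,\qquad
|\hat p-\hat p'|\le4k\,\delta(p,p').
\end{equation}
In particular $\hat p\in\cL$. We attach two random signs to $p=(s,a)$:
\[
G_p=G_{\hat p,s},\qquad
H_p=\begin{cases}\chi(a_i+\theta+U_s)&\text{if }t=s,\\ G_p&\text{if }t\ne s.\end{cases}
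\]
Let $\bar G_p$ and $\bar H_p$ be their conditional expectations given $(t,i,\theta)$. By
(\ref{CHI}),
\begin{equation}\label{CHEAP}
\E_s|H_p-H_{p'}|=\frac2N\sum_i\dist(a_i-a_i',2\Z)\le2\delta(p,p')
\qquad\text{for } p=(s,a),\ p'=(s,a').
\end{equation}
Within a chart $\delta\le8k^{7/2}\varrho$. So (\ref{HAT}) and Lemma \ref{DIRECTIONS} (c) show
that, whenever $p,p'$ lie in a common chart, every test $W$ and every $s$ satisfy
\begin{equation}\label{SAMPLE}
\bigl|(\E-\E_s)[W(G_p-G_{p'})]\bigr|\le M^{-11}\varrho(p,p').
\end{equation}

\begin{defn}\label{DZERO}
Define a signed measure $\tilde\nu$ on $\{-1,1\}^X$ by
\[
\tilde\nu[F]=\E F(G)+\sum_s\E_s[F(H)-F(G)],
\]
and let $\tilde d(p,q)=\tilde\nu[1-f_pf_q]$. For $p\in X_s$ put $\Delta_p=\bar H_p-\bar G_p$ and
\[
\Phi_p=\bar G_p+k\Delta_p+\sqrt k\,\one_{\{t=s\}}(H_p-\bar H_p).
\]
Let $K(p,q)=\E\Phi_p\Phi_q$ and $d_0(p,q)=\frac12\E(\Phi_p-\Phi_q)^2$.
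\end{defn}

By construction $d_0$ has negative type. The point of $\tilde\nu$ is that, within chart $s$, the
two terms involving $G$ nearly cancel by (\ref{SAMPLE}). Each chart is left with its own cuts
$H$, which rarely separate nearby points by (\ref{CHEAP}).

It remains to define the term that provides slack. Take a Poisson process of triples
$(i,z,w)\in\{1,\dots,N\}\times\R\times(0,\infty)$ whose intensity is $1/N$ times the product of
counting measure and Lebesgue measure. For $j_0\le j<j_1$, let $\cP_j$ be the following partition
of $X$. Points of different charts are always separated. Points $(s,a)$ and $(s,a')$ are
separated if some triple with $w\le2^j$ has $z$ between $a_i$ and $a_i'$. Let $\cP_{j_1}$ be the
partition into singletons. These partitions are nested, and for $j<j_1$ the points $p,q$ share a
cell of $\cP_j$ with probability $e^{-2^j\delta(p,q)}$. We write $\mathsf E$ for expectation
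over the partitions.

Call the partitions \textit{$\lambda$-fine on $Y\subseteq X$} if, for every $j$, points of $Y$ in
a common cell of $\cP_j$ satisfy $\delta\le\lambda2^{-j}$. A union bound gives:
\begin{equation}\label{FINE}
\text{if }\lambda\ge\log(4J|Y|^2),\text{ the partitions are $\lambda$-fine on $Y$ with
probability at least }3/4 .
\end{equation}

\begin{defn}
Let $D_j(p,q)$ be $1$ if $\cP_j$ separates $p$ from $q$, and $0$ otherwise. Put
\[
d_1=\sum_j2^{-j}\,\mathsf ED_j,\qquad \lambda_0=\log\bigl(4J(1+2^{j_1})^2\bigr),\qquad
\Lambda=24\lambda_0+14,\qquad d=d_0+\Lambda d_1 .
\]
\end{defn}

Note that $d_1$ is an $\ell_1$-semimetric, that it is positive off the diagonal, and that
\begin{equation}\label{DONE}
d_1\le\min(J\delta,2\ve),\qquad \Lambda\le CL .
\end{equation}

\section{Determining the Local Structure of the Space}

We first compare $d_0$ with $\tilde d$, and then compare $\tilde\nu$ with a non negative measure
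on each small set. The errors are measured as follows.

\begin{defn}
A symmetric function $R$ on pairs from $T\subseteq X$ is \textit{$\eta$-small} if it vanishes on
the diagonal and $|R(p,q)-R(p',q)|\le\eta\varrho(p,p')$ for all $p,p',q\in T$.
\end{defn}

Taking $p'=q$ shows that such a function satisfies $|R|\le\eta\varrho$.

\begin{lem}\label{GRAM}
We have $|K(p,p)-1|\le\zeta$ for all $p$, and $R_0=d_0-\tilde d$ is $3M^{-11}$-small on $X$.
\end{lem}

\begin{proof}
The last term of $\Phi_p$ has conditional mean zero given $(t,i,\theta)$. Both that term and
$\Delta_p$ vanish unless $t$ is the chart of $p$. Suppose that $p\in X_s$ and $q\in X_{s'}$ with
$s\ne s'$. Since $U_s$ and $U_{s'}$ are independent,
\[
K(p,q)=\E\bar G_p\bar G_q+\E_s\Delta_p\bar G_q+\E_{s'}\bar G_p\Delta_q=\tilde\nu[f_pf_q].
\]
If instead $p,q\in X_s$, then expansion gives
\begin{align}
K(p,q)&=\E_sH_pH_q+(\E-\E_s)\bar G_p\bar G_q+(k-1)\E_s\Delta_p\Delta_q,\notag\\
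\tilde\nu[f_pf_q]&=\E_sH_pH_q+(\E-\E_s)G_pG_q .\label{SAME}
\end{align}
By (\ref{HAT}) we have $|\Delta_p|\le\tau_1/\ve$, so the last term of $K(p,q)$ is at most
$k\tau_1^2/\ve^2\le\zeta$ in absolute value. The average of $\bar G_p^2$ over $\theta$ does not
depend on $u$, so $(\E-\E_s)\bar G_p^2=0$. This proves the first claim.

Now $d_0(p,q)=\frac12K(p,p)+\frac12K(q,q)-K(p,q)$ and $\tilde\nu[1]=1$. Therefore
$R_0=R_1+R_2$, where $|R_2|\le2\zeta$, the function $R_1$ vanishes between different charts, and
\[
R_1(p,q)=(\E-\E_s)[G_pG_q-\bar G_p\bar G_q]\qquad(p,q\in X_s).
\]
Both $R_1$ and $R_2$ vanish on the diagonal. For $p,p',q\in X_s$,
\[
R_1(p,q)-R_1(p',q)=(\E-\E_s)[(G_q-\bar G_q)(G_p-G_{p'})],
\]
which is at most $2M^{-11}\varrho(p,p')$ in absolute value by (\ref{SAMPLE}). In particular
$|R_1|\le2M^{-11}\ve$. If $p$ and $p'$ lie in different charts, then $\varrho(p,p')=\ve$ and at
most one of $R_1(p,q)$, $R_1(p',q)$ is non zero. So $R_1$ is $2M^{-11}$-small. Finally $R_2$ is
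$M^{-11}$-small, because $\varrho\ge\tau/N$ off the diagonal.
\end{proof}

\begin{lem}\label{POSITIVE}
Let $T\subseteq X$ with $|T|\le r$. There is a non negative measure $\nu_T$ on $\{-1,1\}^T$
such that
\[
\bigl|(\tilde\nu-\nu_T)[w(f)(f_p-f_{p'})]\bigr|\le M^{-10}\varrho(p,p')\qquad(p,p'\in T)
\]
whenever $w(f)$ is either $f_q$ with $q\in T$ or the indicator of a sign pattern on $T$.
\end{lem}

\begin{proof}
Let $A_s=A_{Y,s}$ with $Y=\{\hat p:p\in T\cap X_s\}$, and let $A=\bigcup_sA_s$. Define
\[
\nu_T[F]=\E[\one_{A^c}F(G)]+\sum_s\E_s[\one_{A_s}F(H)].
\]
By (\ref{HAT}), if $t=s$ and $A_s$ does not occur then $H=G$ on $T$. Hence, for every function
$F$ of $f|_T$,
\begin{equation}\label{DIFF}
(\tilde\nu-\nu_T)[F]=\sum_s(\E-\E_s)[\one_{A_s}F(G)]
-\E\Bigl[\Bigl(\sum_s\one_{A_s}-\one_A\Bigr)F(G)\Bigr].
\end{equation}
Take $F=w(f)(f_p-f_{p'})$ with $p\ne p'$, so that $|F|\le2$.

Given $u$, the event $A_s$ has probability at most $2r\tau_1$. For $s'\ne s$, given $u$,
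$\theta$ and $U_s$, the event $A_{s'}$ has probability at most $r\tau_1/\ve$. Since
$0\le\sum_s\one_{A_s}-\one_A\le\sum_{s<s'}\one_{A_s\cap A_{s'}}$, the last term of (\ref{DIFF})
is at most $2k^2r^2\tau_1^2/\ve\le\zeta\le M^{-11}\varrho(p,p')$ in absolute value.

Each of the other $k$ terms is also at most $M^{-11}\varrho(p,p')$ in absolute value. If $p$ and
$p'$ share a chart, this is (\ref{SAMPLE}), because $\one_{A_s}w(G)$ is a test. Otherwise
$\varrho(p,p')=\ve$, and the term is at most $8r\tau_1\le M^{-11}\ve$. As $k+1\le M$, the lemma
follows.
\end{proof}

\begin{cor}\label{LOCAL}
On each $T\subseteq X$ with $|T|\le r$ we have $d_0=d_T+R$, where $d_T$ is an
$\ell_1$-semimetric and $R$ is $M^{-9}$-small. Moreover,
\begin{equation}\label{LIP}
|d_0(p,q)-d_0(p',q)|\le3\delta(p,p')\qquad\text{for all }p,p',q\in X.
\end{equation}
\end{cor}

\begin{proof}
Let $d_T$ be the semimetric represented by $\nu_T$. The first claim follows from Lemma
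\ref{GRAM} and Lemma \ref{POSITIVE} with $w=f_q$. For the second, we may assume that
$p,p'\in X_s$. By (\ref{SAME}),
\begin{equation}\label{TILDE}
\tilde d(p,p')=\E_s|H_p-H_{p'}|+(\E-\E_s)[G_p(G_p-G_{p'})].
\end{equation}
So (\ref{CHEAP}), (\ref{SAMPLE}) and Lemma \ref{GRAM} give
$d_0(p,p')\le(2+4M^{-11})\delta(p,p')$. Now apply the first claim to $T=\{p,p',q\}$. The triangle
inequality for $d_T$ bounds the left side of (\ref{LIP}) by
$d_0(p,p')+2M^{-9}\varrho(p,p')$.
\end{proof}

To absorb a small function we split it into scales. Let $\cG$ be the event that the partitions
are $M^2$-fine on $X$. By (\ref{SIZE}) and (\ref{FINE}), its probability $\gamma$ is at least
$3/4$.

\begin{lem}\label{SCALES}
Let $R$ be $M^{-9}$-small on $T\subseteq X$, and suppose that $\cG$ occurs. Then
$R=\sum_jR^{(j)}$, where $R^{(j)}(p,q)$ is symmetric, depends only on the cells of $\cP_j$
containing $p$ and $q$, vanishes when these cells coincide, and satisfies
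$|R^{(j)}|\le4M^{-7}2^{-j}$.
\end{lem}

\begin{proof}
In each cell of $\cP_j$ that meets $T$, choose a point of $T$. Let $\pi_jp$ be the point chosen
in the cell of $p$. Put $R^{(j_0)}(p,q)=R(\pi_{j_0}p,\pi_{j_0}q)$, which is at most $M^{-9}\ve$
in absolute value. For $j>j_0$ put
\[
R^{(j)}(p,q)=R(\pi_jp,\pi_jq)-R(\pi_{j-1}p,\pi_{j-1}q).
\]
The sum telescopes to $R$. Since the partitions are nested, $\pi_{j-1}p$ is determined by the
$\cP_j$-cell of $p$. The points $\pi_jp$ and $\pi_{j-1}p$ share a cell of $\cP_{j-1}$, so their
$\varrho$-distance is at most $2M^22^{-j}$. The same holds for $q$, and the bound follows.
\end{proof}

\begin{thm}\label{LOCALTHM}
The function $d$ is a metric on $X$, and every subspace with at most $r$ points embeds
isometrically in $\ell_1$.
\end{thm}

\begin{proof}
Let $|T|\le r$, and write $d_0=d_T+R$ as in Corollary \ref{LOCAL}. On $T$ we have
\[
d=d_T+(\Lambda-1)d_1+\sum_j\mathsf E\bigl[\one_{\cG^c}2^{-j}D_j\bigr]
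+\sum_j\mathsf E\bigl[\one_{\cG}\bigl(2^{-j}D_j+\gamma^{-1}R^{(j)}\bigr)\bigr].
\]
The function $D_j+2^j\gamma^{-1}R^{(j)}$ is a function on pairs of cells of $\cP_j$, of which at
most $r$ meet $T$. Its values on distinct cells are within $6M^{-7}\le1/(3r)$ of $1$. By Lemma
\ref{EQUI} it is an $\ell_1$-semimetric. Hence so is $d$ on $T$. Since $r\ge3$ and $d>0$ off the
diagonal, $d$ is a metric.
\end{proof}

\begin{thm}\label{SATHM}
The metric $d$ is $\lfloor\log_2r\rfloor$-consistent.
\end{thm}

\begin{proof}
Given the partitions, let $\omega_j$ be the law of the function obtained by giving independent
uniform signs $\sigma_Q$ to the cells $Q$ of $\cP_j$. It represents $D_j$. On $\cG$, apply Lemma
\ref{SCALES} to $R_0$ with $T=X$, and let $\omega_j'$ be $\omega_j$ multiplied by the density
\[
1-2^j\gamma^{-1}\sum_{\{Q,Q'\}}R_0^{(j)}(Q,Q')\,\sigma_Q\sigma_{Q'},
\]
where the sum is over unordered pairs of distinct cells. Then $\omega_j'$ represents
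$D_j+2^j\gamma^{-1}R_0^{(j)}$. In its marginal on a set of at most $r$ points, only the cells
meeting that set survive. So the marginal has density at least $1-6r^2M^{-7}>0$. Off $\cG$, put
$\omega_j'=\omega_j$. The signed measure
\[
\nu=\tilde\nu+\sum_j2^{-j}\,\mathsf E\omega_j'+(\Lambda-1)\sum_j2^{-j}\,\mathsf E\omega_j
\]
represents $\tilde d+(d_1+R_0)+(\Lambda-1)d_1=d$.

Let $\pi$ be a non constant sign pattern on a set $T$ with $|T|\le\log_2r$. Choose $p,p'\in T$
with opposite signs so that $\varrho_0=\varrho(p,p')$ is least. The indicator of $\pi$ satisfies
$\one_\pi=\frac12\pi_p\one_\pi\cdot(f_p-f_{p'})$. Lemma \ref{POSITIVE} therefore gives
$\tilde\nu[\one_\pi]\ge-M^{-10}\varrho_0$.

Let $j$ be the least index with $M^22^{-j}<\varrho_0$, or $j=j_1$ if there is none. Then $j>j_0$
and $2^{-j}\ge\varrho_0/(2M^2)$. On $\cG$, no cell of $\cP_j$ contains two points of $T$ with
opposite signs, so $\omega_j[\one_\pi]\ge2^{-|T|}\ge1/r$. Thus
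\[
\nu[\one_\pi]\ge-M^{-10}\varrho_0+\frac{3\varrho_0}{8M^2r}\ge0 .
\]
Remark \ref{CONST} completes the proof.
\end{proof}

\section{Verifying the Hypermetric Inequalities}

Theorem \ref{LOCALTHM} covers the hypermetric inequalities on at most $r$ points. The others
need a separate argument. Fix $b\in\Z^X$ with $\sum_pb_p=1$. Write $b(Q)=\sum_{p\in Q}b_p$ and
\[
Z_j=\sum_{Q\in\cP_j}b(Q)^2-1 .
\]
The numbers $b(Q)$ are integers with sum $1$, so $Z_j\ge0$. The slack of $d_1$ in the inequality
given by $b$ is
\[
B=-\sum_{p,q}b_pb_qd_1(p,q)=\sum_j2^{-j}\,\mathsf EZ_j .
\]
The term $j=j_1$ alone gives the gap inequality
\begin{equation}\label{GAP}
\|b\|_1\le\|b\|_2^2\le1+2^{j_1}B .
\end{equation}
So when $B\le1$ the support of $b$ has at most $M^C$ points, although $X$ itself may have
$M^{Ck}$. This is why the next lemma loses only a factor $\lambda_0\le CL$.

\begin{lem}\label{ROUND}
If $B\le1$, then there is $b'\in\Z^X$ with $\sum_pb_p'=1$ such that
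$\ve(\|b'\|_1-1)\le2B$ and
\[
\Bigl|\sum_p(b_p-b_p')h(p)\Bigr|\le4\lambda_0B
\]
for every $h:X\to\R$ that is $1$-Lipschitz with respect to $\delta$.
\end{lem}

\begin{proof}
Let $Y$ be the support of $b$. By (\ref{GAP}), $|Y|\le1+2^{j_1}$. By (\ref{FINE}) and Markov's
inequality, we can fix partitions that are $\lambda_0$-fine on $Y$ and satisfy
$\sum_j2^{-j}Z_j\le2B$. Restrict them to $Y$.

Choose a centre in each cell, working upwards from the singletons. A cell of $\cP_j$ inherits
the centre of one of its subcells $Q'\in\cP_{j+1}$, and we take one with $b(Q')\ne0$ whenever
possible. Let $b^{(j)}$ be the vector that places the mass $b(Q)$ at the centre of each
$Q\in\cP_j$. Then $b^{(j_1)}=b$. Put $b'=b^{(j_0)}$, so that $\|b'\|_1-1\le Z_{j_0}\le2B/\ve$.

In passing from $b^{(j+1)}$ to $b^{(j)}$, each mass $b(Q')$ moves a distance at most
$\lambda_02^{-j}$. Some mass is non zero, so by the choice of centres some non zero mass does
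not move. Hence
\[
\Bigl|\sum_p(b^{(j+1)}_p-b^{(j)}_p)h(p)\Bigr|
\le\lambda_02^{-j}\Bigl(\sum_{Q'\in\cP_{j+1}}|b(Q')|-1\Bigr)\le\lambda_02^{-j}Z_{j+1}.
\]
Summing over $j_0\le j<j_1$ finishes the proof.
\end{proof}

\begin{thm}\label{HYPTHM}
The metric $d$ is hypermetric.
\end{thm}

\begin{proof}
Put $S=\sum_{p,q}b_pb_qd_0(p,q)$. We must show that $S\le\Lambda B$. Write
$\Phi_b=\sum_pb_p\Phi_p$. By Lemma \ref{GRAM}, (\ref{GAP}) and the bound $\zeta2^{j_1}\le1$,
\begin{equation}\label{SBOUND}
S=\sum_pb_pK(p,p)-\E\Phi_b^2\le1+\zeta+B-\E\Phi_b^2 .
\end{equation}
If $B>1$, this gives $S\le3B$. So assume that $B\le1$, and take $b'$ from Lemma \ref{ROUND}. The
integer $m=\|b'\|_1$ is odd and at most $3/\ve$.

Suppose first that $m=1$, so that $b'$ is the unit mass at some point $q$. The negative type
inequality for $d_0$, applied to $b-b'$, gives
\[
S\le2\sum_pb_pd_0(p,q)=2\sum_p(b_p-b_p')d_0(p,q).
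\]
By (\ref{LIP}) and Lemma \ref{ROUND}, this is at most $24\lambda_0B$.

Now suppose that $m\ge3$. Then $B\ge\ve(m-1)/2\ge\ve m/3$, and in particular $B\ge\zeta$. The
random variable
\[
O=\sum_qb_q'\,\chi(\ip u{\hat q}+\theta)
\]
is an odd integer. So $V=\sgn O$ is a test with $V^2=1$ and $VO\ge1$. It depends only on $u$ and
$\theta$. Thus for $p\in X_s$,
\[
h(p):=\E V\Phi_p=\E V\bar G_p+\E_sV\Delta_p=\E_sVH_p+(\E-\E_s)VG_p .
\]
The last expression, with (\ref{CHEAP}) and (\ref{SAMPLE}), shows that $h$ is $3$-Lipschitz with
respect to $\delta$. The preceding expression, with (\ref{CHI}) and (\ref{HAT}), shows that
\[
\bigl|h(q)-\E V\chi(\ip u{\hat q}+\theta)\bigr|\le\ve+2\tau_1\le2\ve\qquad(q\in X).
\]
Therefore $\sum_qb_q'h(q)\ge\E VO-2\ve m\ge1-6B$, and Lemma \ref{ROUND} gives
\[
\E V\Phi_b=\sum_pb_ph(p)\ge1-6B-12\lambda_0B .
\]
Since $\E\Phi_b^2\ge2\E V\Phi_b-1$, it follows from (\ref{SBOUND}) that
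$S\le\zeta+13B+24\lambda_0B\le\Lambda B$.
\end{proof}

\section{Determining the Distortion, with Applications}

We need three estimates on $d$. By (\ref{LIP}) and (\ref{DONE}),
\begin{equation}\label{WITHIN}
d\le CL^2\delta .
\end{equation}
Next, let $p=p_s(x)$ and $q=p_{s'}(x)$ with $s\ne s'$. Definition \ref{DZERO}, (\ref{CHI}) and
(\ref{HAT}) give $\tilde d(p,q)\le2(|\hat p-\hat q|+2\ve)+4\tau_1\le5\ve$. With Lemma \ref{GRAM}
and (\ref{DONE}), this yields
\begin{equation}\label{ACROSS}
d(p_s(x),p_{s'}(x))\le CLk^{-3}.
\end{equation}
Finally, let $x,y$ be independent and uniform in $[0,1]^k$. We denote expectation over them by
$\E_{x,y}$. For every $u\in\{\pm k^{-1/2}\}^k$,
\[
\E_{x,y}\cos(\pi\ip u{x-y})=\Bigl(\frac{\sin(\pi/2\sqrt k)}{\pi/2\sqrt k}\Bigr)^{2k}
\le e^{-\pi^2/12}<\frac12 .
\]
Also $\pi\dist(z,2\Z)\ge1-\cos\pi z$. So (\ref{TILDE}), (\ref{CHEAP}), (\ref{SAMPLE}) and Lemma
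\ref{GRAM} imply
\begin{equation}\label{AVERAGE}
\E_{x,y}\,d(p_1(x),p_1(y))\ge\frac1\pi-2\tau-4M^{-11}\ge\frac14 .
\end{equation}

\begin{thm}\label{COLLAPSE}
Every $1$-Lipschitz map $F:(X,d)\to\ell_1$ satisfies
\[
\E_{x,y}\|F(p_1(x))-F(p_1(y))\|_1\le CL^{5/2}/\sqrt k .
\]
\end{thm}

\begin{proof}
Let $\varphi(y)=\prod_{l=1}^kk(1-k|y_l|)_+$. This is a Lipschitz probability density supported in
$[-1/k,1/k]^k$, and $\int|\nabla\varphi|\le2k^2$. For a coordinate $f$ of $F$, put
$f_s=f\circ p_s$ and $g_s=f_s*\varphi$. Then $g_s\in C^1([0,1]^k)$. Below, $\sum_f$ denotes the
sum over all coordinates, and $x\in[0,1]^k$.

The function $f_s$ is constant on the regions cut out by the walls of chart $s$. The divergence
theorem gives
\[
\nabla g_s(x)=\sum_ic_{s,i}(x)u_{s,i},\qquad
c_{s,i}(x)=\sum_{z\in\tau\Z}\int_{\ip{u_{s,i}}y=z}[f_s](y)\,\varphi(x-y)\,dy,
\]
where $[f_s]$ is the jump across the wall and $dy$ is surface measure. No two directions of the
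chart are parallel. So at almost every point of a wall, the two adjacent regions give points of
$X_s$ with $\delta=\tau/N$. By (\ref{WITHIN}), $\sum_f|[f_s]|\le CL^2\tau/N$ there.

As a function of $z$, the integral of $\varphi(x-y)$ over $\ip{u_{s,i}}y=z$ is a mixture of
translates of a triangular probability density of height $k^{3/2}$. (Condition on all
coordinates but one.) Its sum over $z\in\tau\Z$ is therefore at most
$\tau^{-1}+k^{3/2}\le2/\tau$. We conclude that
\begin{equation}\label{PERIM}
\sum_f\sum_i|c_{s,i}(x)|\le CL^2 .
\end{equation}
By (\ref{ACROSS}) we also have
\begin{equation}\label{AGREE}
\sum_f|\nabla g_s(x)-\nabla g_1(x)|\le2k^2\cdot CLk^{-3}\le CL/k .
\end{equation}

Fix $f$ and $x$, and choose a unit vector $v$ with $\ip{\nabla g_1(x)}v=|\nabla g_1(x)|$. For
every $s$,
\[
|\nabla g_1(x)|\le|\nabla g_s(x)-\nabla g_1(x)|
+\max_i|\ip{u_{s,i}}v|\cdot\sum_i|c_{s,i}(x)| .
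\]
By Markov's inequality there is an $s$ for which each of the three quantities on the right is at
most four times its average over the charts. Lemma \ref{DIRECTIONS} (b) then gives
\[
|\nabla g_1(x)|\le\frac4k\sum_s|\nabla g_s(x)-\nabla g_1(x)|
+C\sqrt{\frac Lk}\cdot\frac1k\sum_s\sum_i|c_{s,i}(x)| .
\]
Sum over $f$ and use (\ref{PERIM}) and (\ref{AGREE}). This yields
$\sum_f|\nabla g_1(x)|\le CL^{5/2}/\sqrt k$. By Lemma \ref{POINC},
\[
\sum_f\E_{x,y}|g_1(x)-g_1(y)|\le CL^{5/2}/\sqrt k .
\]
If $\|x-x'\|_\infty\le1/k$, then $\delta(p_1(x),p_1(x'))\le k^{-1/2}+\tau$. So (\ref{WITHIN})
gives $\sum_f|f_1(x)-g_1(x)|\le CL^2/\sqrt k$ almost everywhere, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Put $\Theta=\log r+\log\log n$ and $k=\lfloor c'\log n/\Theta\rfloor$, where $c'>0$ is a small
absolute constant. Let $C'$ be an absolute constant that is large in terms of $c'$. If
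$\log n\le C'\Theta^6$, a two-point space satisfies the theorem provided that $c\le C'^{-1/2}$.

Otherwise $k$ is large and $L=\log(kr)\le\Theta\le k^{1/5}$, so the construction of Section 3
applies. By (\ref{SIZE}) and the choice of $c'$, we have $2|X|^2\le n$. Theorems \ref{HYPTHM},
\ref{LOCALTHM} and \ref{SATHM} give (a), (b) and (c). Comparing (\ref{AVERAGE}) with Theorem
\ref{COLLAPSE} gives
\[
c_1(X,d)\ge\frac{\sqrt k}{CL^{5/2}}\ge\frac{c\sqrt{\log n}}{\Theta^3}.\qedhere
\]
\end{proof}

Chang, Naor and Ren \cite{CNR} proved that every $n$-point metric space of negative type embeds
in Hilbert space, and hence in $\ell_1$, with distortion at most $C\sqrt{\log n}$. Combining this
with Theorem \ref{MAIN} for $r=4$ gives the following.

\begin{cor}
The supremum of $c_1(X,d)$ over all hypermetric spaces with at most $n$ points lies between
$c\sqrt{\log n}/(\log\log n)^3$ and $C\sqrt{\log n}$.
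\end{cor}

In the \textit{uniform Sparsest Cut} problem one is given capacities $w_{pq}\ge0$ and minimizes
$\sum w_{pq}e(p,q)/\sum e(p,q)$ over non zero cut semimetrics $e$. The Goemans--Linial relaxation
minimizes the same ratio over all non zero semimetrics of negative type. Its \textit{integrality
gap} is the largest ratio between the two minima.

\begin{cor}
Strengthen the Goemans--Linial relaxation by requiring properties (a), (b) and (c) of Theorem
\ref{MAIN}. On uniform instances with at most $n$ vertices, its integrality gap is still at least
$c\sqrt{\log n}/(\log r+\log\log n)^3$.
\end{cor}

\begin{proof}
We may assume that we are in the second case of the proof of Theorem \ref{MAIN}. Let $\mu$ be the
law of $p_1(x)$. Form $X'$ by replacing each $p\in X$ with $1+\lfloor|X|^2\mu(p)\rfloor$ copies
at mutual distance zero. Then $|X'|\le2|X|^2\le n$, and $d$ satisfies (a), (b) and (c) on $X'$.

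The uniform measure on $X'$ projects to a measure within $1/|X|\le1/k$ of $\mu$ in total
variation. Also $d\le C$, by Lemma \ref{GRAM} and (\ref{DONE}). So (\ref{AVERAGE}) and Theorem
\ref{COLLAPSE} show that every $\ell_1$-semimetric $e\le d$ on $X'$ satisfies
$\sum e\le CL^{5/2}k^{-1/2}\sum d$.

Maximizing $\sum e$ subject to $e\le d$ is a linear program in the weights of the cuts. Its dual
provides $w_{pq}\ge0$ such that $\sum we\ge\sum e$ for every cut semimetric $e$, while
$\sum wd\le CL^{5/2}k^{-1/2}\sum d$. These are the required capacities.
\end{proof}

\begin{rem}
Two questions remain open here. We do not know whether the factor $(\log\log n)^3$ can be removed
for hypermetric spaces, as it can for negative type \cite{NY}. We also prove nothing about the
higher levels of the Lasserre hierarchy, which require positivity on the squares of all
polynomials of low degree and not only of linear ones.
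\end{rem}

\begin{thebibliography}{99}

\bibitem{BGH} B. Barak, P. Gopalan, J. H{\aa}stad, R. Meka, P. Raghavendra and D. Steurer,
\textit{Making the long code shorter}, SIAM J. Comput. \textbf{44} (2015), 1287--1324.

\bibitem{CNR} A. Chang, A. Naor and K. Ren, \textit{Random zero sets with local growth
guarantees}, arXiv:2410.21931.

\bibitem{C} M. Charikar, \textit{Similarity estimation techniques from rounding algorithms},
Proc. 34th ACM Symposium on Theory of Computing (2002), 380--388.

\bibitem{CMM} M. Charikar, K. Makarychev and Y. Makarychev, \textit{Local global tradeoffs in
metric embeddings}, SIAM J. Comput. \textbf{39} (2010), 2487--2512.

\bibitem{DL} M. M. Deza and M. Laurent, \textsl{Geometry of Cuts and Metrics}, Algorithms and
Combinatorics \textbf{15}, Springer (1997).

\bibitem{DW} I. Doust and A. Weston, \textit{Enhanced negative type for finite metric trees},
J. Funct. Anal. \textbf{254} (2008), 2336--2364.

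\bibitem{KM} D. Kane and R. Meka, \textit{A PRG for Lipschitz functions of polynomials with
applications to sparsest cut}, Proc. 45th ACM Symposium on Theory of Computing (2013), 1--10.

\bibitem{K} J. B. Kelly, \textit{Metric inequalities and symmetric differences}, Inequalities II,
Academic Press (1970), 193--212.

\bibitem{KS} S. Khot and R. Saket, \textit{SDP integrality gaps with local
$\ell_1$-embeddability}, Proc. 50th IEEE Symposium on Foundations of Computer Science (2009),
565--574.

\bibitem{KV} S. Khot and N. Vishnoi, \textit{The Unique Games Conjecture, integrality gap for cut
problems and embeddability of negative-type metrics into $\ell_1$}, J. ACM \textbf{62} (2015),
Article 8.

\bibitem{NY} A. Naor and R. Young, \textit{Vertical perimeter versus horizontal perimeter},
Ann. of Math. \textbf{188} (2018), 171--279.

\bibitem{O} OpenAI, preprint on near-square-root logarithmic integrality gaps for uniform
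sparsest cut (2026). Cited from memory.

\bibitem{P} G. Pisier, \textit{Probabilistic methods in the geometry of Banach spaces}, Lecture
Notes in Math. \textbf{1206}, Springer (1986), 167--241.

\bibitem{RS} P. Raghavendra and D. Steurer, \textit{Integrality gaps for strong SDP relaxations
of Unique Games}, Proc. 50th IEEE Symposium on Foundations of Computer Science (2009), 575--585.

\bibitem{S} I. J. Schoenberg, \textit{Metric spaces and positive definite functions}, Trans.
Amer. Math. Soc. \textbf{44} (1938), 522--536.

\end{thebibliography}

\end{document}
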